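# Two electrodes suffice for dynamic electrical impedance tomography of a stirred fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamic electrical impedance tomography (EIT) follows a moving conductivity with far fewer measurements per frame than unknowns. We show that motion can supply all of the missing information. Let a known, arbitrarily weak, random stirring be added to an unknown flow. Then the current through one pair of electrodes, recorded over an arbitrarily short time, determines every bounded measurable conductivity, in every dimension $d\ge2$. In a disk, two stirrers are enough. For $C^{1,\lambda}$ conductivities and stirring at all scales, we give an explicit online method that converges at a Hölder rate, where static EIT allows only a logarithmic one. The method needs no initial guess, no forward solver, and no knowledge of the background flow or the electrodes.

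## 1 Introduction

Electrical impedance tomography is attractive for monitoring pipes and mixing vessels because it is fast. Each frame, however, consists of only a few numbers. Dynamic reconstruction methods rest on the hope that many frames, tied together by the motion of the medium, hold the information that a single frame lacks. We prove that they can hold all of it.

Conceptually, the problem is to recover the conductivities $(\sigma_t)_{0\le t\le T}$ in $\Omega\subset\mathbb R^d$ from
$$
y(t)=P(\sigma_t)\quad\text{subject to}\quad \partial_t\sigma+v\cdot\nabla\sigma=f. \tag{1}
$$
Here $v$ is the velocity and $f$ a source. We take $P$ to be a single scalar, the power dissipated in the complete electrode model (CEM) at fixed electrode potentials. For two electrodes at unit voltage, this is the current between them.

Such problems have long been treated by state estimation [27, 24]. Dizon, Jauhiainen and Valkonen [12] treat them in real time by online optimisation, and prove regret bounds. They derive the necessary growth conditions from a lower bound on the Gauss–Newton matrix of each individual frame. The rank of this matrix is at most the number of measurements, which in their experiments is 240, against 2917 unknowns. Later works add a regularisation theory [19] and single-loop PDE solvers [20]. To our knowledge, it has remained open whether the data stream can determine a general conductivity.

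Static theory cannot settle this. Sufficiently many electrodes determine a finite-dimensional family of piecewise analytic conductivities [16]. Recent results with one random boundary current need a finite-dimensional or piecewise polynomial prior [1, 17]. The full Dirichlet-to-Neumann map determines $L^\infty$ conductivities in the plane [7], and Lipschitz or $W^{1,d}$ conductivities for $d\ge3$ [10, 11], but a recent preprint gives an $L^\infty$ counterexample for $d=3$ [26]. Even with full data and $C^k$ bounds, stability is only logarithmic [2, 25].

Our hypothesis is that
$$
v_t=b_t+z_t,
$$
where the *drift* $b$ is unknown but Lipschitz in time, and the *dither* $z$ is known but rough in time. The source $f$ is also unknown. In Sections 2 and 3, we will

(a) *prove that, for suitable dithers of any amplitude, the scalar signal $y$ determines $\sigma_t\in L^\infty(\Omega)$ for all $t$, in every dimension $d\ge2$* (Theorem 3.4), *and*

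(b) *show that in a ball, $d(d-1)$ explicit fields with Brownian amplitudes form such a dither* (Example 2.4).

For $C^{1,\lambda}$ conductivities equal to one near the boundary, and dithers that act at all scales, in Section 4,

(c) *we will construct a causal method with uniform error $O(\varepsilon^\alpha)$, where $\varepsilon$ bounds the noise and the frame interval* (Theorem 4.4).

The closest earlier approach is acousto-electric tomography [4, 8]; see also [5] for imaging by acoustic displacement. There a controlled wave perturbs a static medium, and the first-order response gives interior data for a second inverse problem. Our medium moves in an unknown way, our perturbation is incompressible, and we use the higher-order response.

Several of our tools are borrowed. Observability through iterated Lie derivatives is classical in control theory [18]. Separating a rough term from a smoother one is the principle behind the Norris lemma and "true roughness" [15, 13]. Correlation with a random input goes back to [23], and higher-order linearisation in inverse problems to [22].

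**Additional notation.** Throughout, $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz domain. The space $C^k$ consists of functions on $\mathbb R^d$ with bounded continuous derivatives up to order $k$. We write $\mathcal X$ for the vector fields that lie in every $C^k$ and vanish on $\partial\Omega$. Their bracket is $[\xi,\eta]=D\eta\,\xi-D\xi\,\eta$, and their flows are $\exp(s\xi)$. We set
$$
\mathcal V:=\operatorname{span}\{\omega\nabla\psi\mid \omega=-\omega^T\in\mathbb R^{d\times d},\ \psi\in C_c^\infty(\Omega)\},\qquad J_{ij}:=e_je_i^T-e_ie_j^T .
$$
The fields in $\mathcal V$ are divergence-free. The fundamental solution of $\Delta$ is $\Gamma$, and $\Pi=\nabla\Delta^{-1}\operatorname{div}$ is the orthogonal projection of $L^2(\mathbb R^d;\mathbb R^d)$ onto the curl-free fields. A number is *dyadic* if it equals $2^{-k}$ for an integer $k\ge0$.

## 2 Online demodulation for transported fields

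This section is not specific to EIT. Let $\phi_t$ be the flow of $v_t=b_t+z_t$ with $\phi_0=\mathrm{id}$, and let $a_t:=\sigma_t\circ\phi_t$. The transport equation in (1) then says that $\dot a_t=f_t\circ\phi_t$. The state $p_t:=(a_t,\phi_t)$ lies in the open set
$$
\mathcal U:=\{(a,\phi)\in L^\infty(\Omega)\times(\mathrm{id}+C^1)\mid \operatorname{ess\,inf}a>0,\ \inf\det D\phi>0\}.
$$
An *observable* is a $C^\infty$ function $G:\mathcal U\to\mathbb R$. Its derivative along a field $\xi\in C^1$ is
$$
L_\xi G(a,\phi):=D_\phi G(a,\phi)[\xi\circ\phi].
$$
For $\xi,\eta\in\mathcal X$, the function $L_\xi G$ is again an observable, and $L_\xi L_\eta-L_\eta L_\xi=L_{[\xi,\eta]}$.

Our aim is to compute the signal $L_\xi G(p_t)$ from the signal $G(p_t)$ and the dither. The output is of the same kind as the input, so the operation can be repeated.

For dyadic $h$ and $t\in h\mathbb N$, put $n:=\lceil h^{-1/2}\rceil$ and
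$$
t_j:=t-(2j-1)h,\qquad Z_j:=h^{-3/2}\int_0^h(z_{t_j+s}-z_{t_j-s})\,ds\qquad(j=1,\dots,n).
$$
Given a differential operator $\Lambda$ and $\xi\in\mathcal V$, we define the filter
$$
\mathcal D^h_\xi y(t):=\frac1n\sum_{j=1}^n\frac{y(t_j+h)-2y(t_j)+y(t_j-h)}{h^{3/2}}\,\langle Z_j,\Lambda\xi\rangle_{L^2}. \tag{2}
$$
It uses only the window $[t-2nh,t]$, whose length is at most $4\sqrt h$.

### 2.1 Assumptions

**Assumption 2.1 (Regularity of the evolution).** The maps $b,z:[0,T]\to C^1$ are continuous, and their values vanish on $\partial\Omega$. The map $a:[0,T]\to L^\infty(\Omega)$ is differentiable. For some $M\ge1$ and all $s,t$:

1. $\|b_t\|_{W^{2,\infty}},\|z_t\|_{W^{2,\infty}}\le M$ and $\|b_s-b_t\|_{C^1}\le M|s-t|$.
2. $M^{-1}\le a_t\le M$, $\|\dot a_t\|_\infty\le M$, and $\|\dot a_s-\dot a_t\|_\infty\le M|s-t|$.

Pure transport is the case of constant $a$. No spatial regularity of the conductivity is required, and $b$ and $a$ may depend on $z$ in any way.

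We say that $z$ *excites* $\xi\in\mathcal X$ if, for every $\varepsilon>0$, every open subinterval of $[0,T]$ contains $s,t$ such that, for some $c\in\mathbb R$,
$$
\|c(z_s-z_t)-\xi\|_{C^1}\le\varepsilon\quad\text{and}\quad |c|\,|s-t|\le\varepsilon. \tag{3}
$$
Let $\mathfrak g(z)$ be the smallest Lie subalgebra of $\mathcal X$ that contains the excited fields and is closed in $\mathcal X$ for the $C^1$ norm. For uniqueness, we assume:

**Assumption 2.2 (Excitation).** $\mathcal V\subset\mathfrak g(z)$.

For rates, we instead assume:

**Assumption 2.3 (Persistent excitation).** There are a constant-coefficient differential operator $\Lambda$ of order $\mu$ and a constant $C_z$ such that, for all dyadic $h$, all $t\in h\mathbb N\cap[2nh,T]$, and all $\xi\in\mathcal V$,
$$
\frac1n\sum_{j=1}^n\|Z_j\|_{W^{2,\infty}}^2\le C_z,\qquad
\Bigl\|\frac1n\sum_{j=1}^n\langle Z_j,\Lambda\xi\rangle_{L^2} Z_j-\xi\Bigr\|_{C^1}\le C_zh^{1/6}\|\Lambda\xi\|_{L^2}.
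$$

Both assumptions concern only the dither. We verify the next two examples in Appendix A. In both, $z_t=\theta\sum_kB^k_t\eta_k$ for independent Brownian motions $B^k$ and an arbitrary amplitude $\theta>0$.

**Example 2.4 (Finitely many stirrers).** Let $\Omega$ be the unit ball, and $\psi_0(x):=\exp(-3/(1-|x|^2))$, extended by zero. Let the $\eta_k$ be the $d(d-1)$ fields
$$
J_{ij}\nabla\psi_0\quad\text{and}\quad J_{ij}\nabla(x_i\psi_0)\qquad(i<j).
$$
Then Assumption 2.2 holds almost surely.

**Example 2.5 (Stirring at all scales).** Let $\Omega$ be arbitrary and $s>d+2$ an integer. Let $(\eta_k)$ be an orthonormal basis of the closure of $\mathcal V$ in $H^s(\mathbb R^d)$, with the inner product $\langle\xi,(1-\Delta)^s\eta\rangle$. Then Assumptions 2.2 and 2.3 hold almost surely, with $\Lambda=\frac3{2\theta^2}(1-\Delta)^s$.

**Remark 2.6.** A known white-in-time body force on a fluid of unit density gives a velocity of the form $b+z$. Here $\dot b$ collects all the other terms of the momentum equation, and we need only bounds on them.

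Some roughness is necessary. If $z$ is Lipschitz in time, then $b=-z$ is admissible and the medium may be at rest. Finitely many electrodes then cannot determine it, since no continuous map into a space of lower dimension is injective on a ball.

### 2.2 Analysis of the signal

The first lemma shows that the roughness of the derivative of the signal comes from the dither alone.

**Lemma 2.7.** *Let Assumption 2.1 hold. Let $G$ be an observable, and let $C_G$ bound $DG$ and $D^2G$ along the path $(p_t)$. Put $g(t):=G(p_t)$ and $\ell_t(\xi):=L_\xi G(p_t)$. Then, with $C=C(d,M,T)$,*
$$
|\ell_t(\xi)|\le CC_G\|\xi\|_{C^1},\qquad |\ell_s(\xi)-\ell_t(\xi)|\le CC_G|s-t|\,\|\xi\|_{W^{2,\infty}}, \tag{4}
$$
$$
|g'(s)-g'(t)-\ell_t(z_s-z_t)|\le CC_G|s-t|. \tag{5}
$$

*Proof.* The path is $C^1$, and $\dot p_t=(\dot a_t,v_t\circ\phi_t)$ is bounded by $C$. Hence $t\mapsto DG(p_t)$ is Lipschitz with constant $CC_G$. Moreover,
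$$
\|\xi\circ\phi_t\|_{C^1}\le C\|\xi\|_{C^1},\qquad \|\xi\circ\phi_s-\xi\circ\phi_t\|_{C^1}\le C|s-t|\,\|\xi\|_{W^{2,\infty}}.
$$
This gives (4). Next, $g'(t)=D_aG(p_t)\dot a_t+\ell_t(v_t)$. The first term is Lipschitz in $t$. For the second,
$$
\ell_s(v_s)-\ell_t(v_t)=\ell_t(z_s-z_t)+\ell_t(b_s-b_t)+(\ell_s-\ell_t)(v_s).
$$
Applying (4) to the last two terms proves (5). ∎

**Lemma 2.8.** *Let $(p_t)$ and $(\tilde p_t)$ satisfy Assumption 2.1 with the same dither $z$. If two observables satisfy $G(p_t)=\tilde G(\tilde p_t)$ for all $t$, then*
$$
L_{\xi_1}\cdots L_{\xi_m}G(p_t)=L_{\xi_1}\cdots L_{\xi_m}\tilde G(\tilde p_t)\quad\text{for all $t$ and all }\xi_1,\dots,\xi_m\in\mathfrak g(z).
$$

*Proof.* Let $\mathcal I$ be the space of all pairs of observables whose signals agree. Let $\mathfrak a$ consist of those $\xi\in\mathcal X$ for which $L_\xi$ maps $\mathcal I$ into itself. It is a Lie algebra by the commutator formula, and it is $C^1$-closed by (4). It therefore suffices to show that $\mathfrak a$ contains every excited $\xi$.

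For a pair in $\mathcal I$, subtracting the two instances of (5) gives $|(\ell_t-\tilde\ell_t)(z_s-z_t)|\le C|s-t|$. By (3) and (4), every interval then contains a $t$ with $|(\ell_t-\tilde\ell_t)(\xi)|\le C\varepsilon$. This expression is continuous in $t$, and $\varepsilon$ is arbitrary, so it vanishes identically. ∎

The filter (2) makes one step of this argument quantitative.

**Lemma 2.9.** *Let Assumptions 2.1 and 2.3 hold, and let $t\in h\mathbb N\cap[2nh,T]$. If $|y(s)-G(p_s)|\le\varepsilon$ for $s\in h\mathbb N\cap[t-2nh,t]$, then*
$$
|\mathcal D_\xi^hy(t)-L_\xi G(p_t)|\le C\|\Lambda\xi\|_{L^2}\bigl(\varepsilon h^{-3/2}+C_Gh^{1/6}\bigr)\quad\text{for all }\xi\in\mathcal V .
$$

*Proof.* The second difference of $g$ at $t_j$ is $\int_0^h(g'(t_j+s)-g'(t_j-s))\,ds$. By (5), it equals $h^{3/2}\ell_{t_j}(Z_j)+O(C_Gh^2)$. Since $|t_j-t|\le4\sqrt h$, (4) shows that the $j$th quotient in (2) is
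$$
\ell_t(Z_j)+O\bigl(\varepsilon h^{-3/2}+C_Gh^{1/2}(1+\|Z_j\|_{W^{2,\infty}})\bigr).
$$
We multiply by $\langle Z_j,\Lambda\xi\rangle$, which is $O(\|Z_j\|_\infty\|\Lambda\xi\|_{L^2})$, and average. The first bound of Assumption 2.3 controls the error terms. By the second bound and (4), the main term is $\ell_t(\xi)+O(C_Gh^{1/6}\|\Lambda\xi\|_{L^2})$. ∎

## 3 The dynamic EIT problem

We describe the measurement in Section 3.1. In Section 3.2 we pass from its Lie derivatives to finite rearrangements of the medium. In Section 3.3 we use these to prove uniqueness.

### 3.1 Problem description

An *electrode configuration* consists of $N\ge2$ disjoint nonempty open sets $\partial\Omega_i\subset\partial\Omega$, contact impedances $\zeta_i>0$, and potentials $U_i$ that are not all equal. A conductivity is a function $\sigma\in L^\infty(\Omega)$ with a positive lower bound. The dissipated power is
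$$
P(\sigma):=\min_{u\in H^1(\Omega)}\int_\Omega\sigma|\nabla u|^2+\sum_{i=1}^N\frac1{\zeta_i}\int_{\partial\Omega_i}(u-U_i)^2 .
$$
The minimiser $u$ is the CEM potential [28]. Testing its Euler–Lagrange equation with $u$ gives $P(\sigma)=\sum_iU_iI_i$, where $I_i$ is the current entering through electrode $i$. A constant solution would have to equal every $U_i$, so $\nabla u\not\equiv0$.

Expanding around $u$, we obtain for any conductivity $\sigma+\rho$ that
$$
P(\sigma+\rho)-P(\sigma)=\min_{w\in H^1(\Omega)}\int_\Omega\Bigl(\rho\,(|\nabla u|^2+2\nabla u\cdot\nabla w)+(\sigma+\rho)|\nabla w|^2\Bigr)+\sum_i\frac1{\zeta_i}\int_{\partial\Omega_i}w^2. \tag{6}
$$
Under uniform upper and lower bounds on the conductivities, this is $O(\int|\rho||\nabla u|^2)$. Thus $P$ is then continuous for convergence in measure.

The definition of $P$ extends to symmetric positive definite matrix fields. We set
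$$
F(a,\phi):=P\bigl(a\det(D\phi)\,D\phi^{-1}D\phi^{-T}\bigr).
$$
The minimiser solves a coercive linear equation that depends affinely on the coefficient. Hence $F$ is real-analytic on $\mathcal U$. Each of its derivatives is bounded wherever $a$, $1/a$, $D\phi$ and $D\phi^{-1}$ are bounded.

If $\phi$ is a diffeomorphism that preserves $\Omega$ and fixes $\partial\Omega$ pointwise, a change of variables gives $F(a,\phi)=P(\sigma)$ for $\sigma=a\circ\phi^{-1}$. For $\xi_1,\dots,\xi_m\in\mathcal V$, it follows that
$$
L_{\xi_1}\cdots L_{\xi_m}F(a,\phi)=\partial_{s_1}\cdots\partial_{s_m}P(\sigma\circ\Phi_{\mathbf s}^{-1})\big|_{\mathbf s=0}=:P_{\xi_1\dots\xi_m}(\sigma), \tag{7}
$$
where $\Phi_{\mathbf s}:=\exp(s_m\xi_m)\circ\dots\circ\exp(s_1\xi_1)$.

### 3.2 From derivatives to rearrangements

Let $\tilde P$ and $\tilde F$ belong to a second electrode configuration, possibly the same one. We call $(\sigma,\tilde\sigma)$ *indistinguishable* if
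$$
P_{\xi_1\dots\xi_m}(\sigma)=\tilde P_{\xi_1\dots\xi_m}(\tilde\sigma)\quad\text{for all }m\ge0\text{ and }\xi_1,\dots,\xi_m\in\mathcal V.
$$

Flows of smooth fields are in general not analytic in time, so we cannot simply sum Taylor series. We use a special class. A *twist* is a field $\eta=\omega\nabla\psi\in\mathcal V$, where $\psi(x)=\Psi(|x-x_0|^2)$ is supported in a ball inside $\Omega$ and $\Psi$ is smooth. Its flow is
$$
\Theta_s(x)=x_0+\exp\bigl(2s\Psi'(|x-x_0|^2)\,\omega\bigr)(x-x_0),
$$
so $s\mapsto\Theta_s-\mathrm{id}$ is entire with values in every $C^k$.

**Lemma 3.1.** *If $(\sigma,\tilde\sigma)$ is indistinguishable and $\Theta_s$ is the flow of a twist $\eta$, then $(\sigma\circ\Theta_s^{-1},\tilde\sigma\circ\Theta_s^{-1})$ is indistinguishable for all $s\in\mathbb R$.*

*Proof.* Fix $\xi_1,\dots,\xi_m\in\mathcal V$ and put
$$
\varphi(s):=\partial_{s_1}\cdots\partial_{s_m}\bigl[F(\sigma,\Theta_s\circ\Phi_{\mathbf s})-\tilde F(\tilde\sigma,\Theta_s\circ\Phi_{\mathbf s})\bigr]_{\mathbf s=0}.
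$$
By the chain rule, this is a finite sum of derivatives of $F$ and $\tilde F$ at $\Theta_s$, evaluated on fixed linear differential expressions in $\Theta_s$. Hence $\varphi$ is real-analytic on $\mathbb R$. Its $j$th derivative at zero is the difference of the quantities (7) for the word $\xi_1\dots\xi_m\eta\dots\eta$ with $j$ copies of $\eta$. These differences vanish, so $\varphi\equiv0$.

Now $\Theta_s\circ\exp(s_i\xi_i)=\exp(s_i\xi_i')\circ\Theta_s$, where $\xi_i'$ is the push-forward of $\xi_i$ by $\Theta_s$. Thus $\varphi(s)=0$ is the required identity for the word $\xi'_1\dots\xi'_m$.

It remains to see that every word arises in this way. A field belongs to $\mathcal V$ exactly when its contraction with the volume form is the differential of a compactly supported $(d-2)$-form in $\Omega$. Since $\Theta_s$ preserves volume, the push-forward maps $\mathcal V$ onto itself. ∎

The half-turns in the next proof are a classical device for approximating measure-preserving maps; compare [9].

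**Lemma 3.2.** *Let $(\sigma,\tilde\sigma)$ be indistinguishable and $K\subset\Omega$ compact. For every sufficiently fine cubic grid, and every map $S$ that permutes by translations the grid cubes contained in $K$, we have $P(\sigma\circ S^{-1})=\tilde P(\tilde\sigma\circ S^{-1})$.*

*Proof.* We equip the measure-preserving bijections of $\Omega$ with the strong operator topology of their action on $L^2(\Omega)$. They form a topological group, in which convergence in measure implies convergence. Let $\mathcal G$ be the closed subgroup generated by the flows of twists. By Lemma 3.1 and the continuity of $P$ and $\tilde P$, the identity holds for all $S\in\mathcal G$.

Any $\psi\in C_c^\infty(\Omega)$ is a $C^2$ limit of finite sums of radial bumps: mollify, and take Riemann sums. Hence every $\xi\in\mathcal V$ is a $C^1$ limit of finite sums of twists. By the Lie–Trotter formula, $\exp(s\xi)\in\mathcal G$.

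Next, let $Q\subset\Omega$ be a closed axis-parallel box, centred for convenience at the origin. Its *half-turn* changes the signs of two coordinates $x_i,x_j$ inside $Q$, and is the identity elsewhere. We claim that it lies in $\mathcal G$.

Choose an even function $H(x_i,x_j)$, homogeneous of degree two, and smooth and positive off the origin, such that $\{H\le1\}$ lies inside and nearly fills the corresponding rectangle. By homogeneity, all nontrivial orbits of $J_{ij}\nabla H$ have the same period. By evenness, the flow at half this period changes both signs. Take $\psi=\chi(H)\chi_1$, where:

- $\chi$ is constant near $0$, vanishes on $[1,\infty)$, and has derivative one on most of $[0,1]$;
- $\chi_1$ is a cut-off in the remaining coordinates that equals one on most of the cross-section of $Q$.

The flow of $J_{ij}\nabla\psi$ at half the period agrees with the half-turn outside a set of arbitrarily small measure. This proves the claim.

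Two adjacent cubes are exchanged by a half-turn of their union followed by a half-turn of each. For a fine grid, any two cubes in $K$ are joined by a chain of adjacent cubes in $\Omega$. Hence $S\in\mathcal G$. ∎

### 3.3 Uniqueness

We now exchange two tiny parcels of fluid, and vary the shape of one of them.

Let $B$ be a ball and $\mathcal E$ a spheroid, both of unit volume and centred at the origin. We recall that the Hessian of $\Gamma*1_{\mathcal E}$ is a constant matrix $\mathbf L$ inside $\mathcal E$; see [21]. It has an eigenvalue $l$ along the axis of $\mathcal E$, and the eigenvalue $(1-l)/(d-1)$ across it. As the aspect ratio varies, $l$ ranges over $(0,1)$. We write $E_\parallel$ and $E_\perp$ for the corresponding components of a vector $E$.

For distinct $x_1,x_2\in\Omega$ and small $r$, choose equally many fine grid cubes in $x_1+r\mathcal E$ and in $x_2+rB$, leaving out volume $o(r^d)$. Let $S_r$ exchange them in pairs. We call a point *regular* if it is a Lebesgue point of $\sigma$ and an $L^2$ Lebesgue point of $\nabla u$. The next lemma adapts the small-inclusion asymptotics of [6] to such points.

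**Lemma 3.3.** *Let $x_1\ne x_2$ be regular, $\kappa:=\sigma(x_2)/\sigma(x_1)-1$, and $E:=\sqrt{\sigma(x_1)}\,\nabla u(x_1)$. Then, for a number $m_2$ that does not depend on $\mathcal E$,*
$$
\lim_{r\to0}\frac{P(\sigma\circ S_r^{-1})-P(\sigma)}{r^d}=\frac{\kappa|E_\parallel|^2}{1+\kappa l}+\frac{\kappa|E_\perp|^2}{1+\kappa(1-l)/(d-1)}+m_2 .
$$

*Proof.* Put $\sigma_r:=\sigma\circ S_r^{-1}$. The functions $\sigma_r(x_i+r\,\cdot)$ converge in $L^1_{\rm loc}$ to
$$
\gamma_1:=\sigma(x_1)(1+\kappa1_{\mathcal E})\quad\text{and}\quad\gamma_2:=\sigma(x_2)+(\sigma(x_1)-\sigma(x_2))1_B .
$$
We claim that the limit is $m_1+m_2$, where
$$
m_i:=\min_{V}\int_{\mathbb R^d}(\gamma_i-\sigma(x_i))\bigl(|\nabla u(x_i)|^2+2\nabla u(x_i)\cdot V\bigr)+\gamma_i|V|^2
$$
and $V$ ranges over the curl-free $L^2$ fields.

Gradients of functions $w_i\in C_c^\infty(\mathbb R^d)$ are dense among these fields. Inserting $w=\sum_irw_i((\cdot-x_i)/r)$ into (6) therefore gives the upper bound.

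For the lower bound, comparison with $w=0$ shows that the minimiser of (6) satisfies $\|\nabla w_r\|_{L^2}^2\le Cr^d$. Extend $\nabla w_r$ by zero. Along a subsequence that realises the lower limit, the fields $(\nabla w_r)(x_i+r\,\cdot)$ converge weakly to curl-free $V_i\in L^2(\mathbb R^d)$. The terms of (6) with the factor $\rho=\sigma_r-\sigma$ converge after rescaling, because the $x_i$ are regular. We discard the boundary term, and keep the quadratic term only on the disjoint balls $B(x_i,Rr)$. Weak lower semicontinuity, followed by $R\to\infty$, proves the claim.

Clearly $m_2$ does not depend on $\mathcal E$. The Euler–Lagrange equation for $m_1$ is
$$
V=-\kappa\Pi\bigl(1_{\mathcal E}(\nabla u(x_1)+V)\bigr).
$$
It is solved by $V=-\kappa\Pi(1_{\mathcal E}V_0)$ with $V_0=(\mathrm{Id}+\kappa\mathbf L)^{-1}\nabla u(x_1)$. Hence $m_1=\kappa E\cdot(\mathrm{Id}+\kappa\mathbf L)^{-1}E$. ∎

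We can now prove the first main theorem.

**Theorem 3.4 (Uniqueness).** *Let $(\sigma_t)$ and $(\tilde\sigma_t)$ satisfy Assumption 2.1, with possibly different drifts and sources, but with the same dither. Let the dither satisfy Assumption 2.2. If*
$$
P(\sigma_t)=P(\tilde\sigma_t)\quad\text{for all }t\in[0,T],
$$
*then $\sigma_t=\tilde\sigma_t$ a.e. in $\Omega$ for all $t\in[0,T]$.*

*If instead $P(\sigma_t)=\tilde P(\tilde\sigma_t)$ for all $t$, with two different electrode configurations, then each $\tilde\sigma_t/\sigma_t$ is constant in space.*

*Proof.* Fix $t$, and drop it from the notation. By Lemma 2.8 and (7), the pair $(\sigma,\tilde\sigma)$ is indistinguishable. Let $x_1\ne x_2$ be regular for both conductivities, and define $\kappa,E$ and $\tilde\kappa,\tilde E$ as in Lemma 3.3. We first show that
$$
\kappa\ne0\text{ and }E\ne0\quad\Longrightarrow\quad\tilde\kappa=\kappa\text{ and }\tilde E\ne0. \tag{8}
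$$

Take the axis of $\mathcal E$ along $E$. By Lemmas 3.2 and 3.3, the rational function
$$
l\mapsto\frac{\kappa|E|^2}{1+\kappa l}-\frac{\tilde\kappa|\tilde E_\parallel|^2}{1+\tilde\kappa l}-\frac{\tilde\kappa|\tilde E_\perp|^2}{1+\tilde\kappa(1-l)/(d-1)}
$$
is constant on $(0,1)$, so it has no poles. This excludes $\tilde\kappa=0$. We may therefore rewrite the function as
$$
\frac{|E|^2}{l+1/\kappa}-\frac{|\tilde E_\parallel|^2}{l+1/\tilde\kappa}+\frac{(d-1)|\tilde E_\perp|^2}{l-1-(d-1)/\tilde\kappa}.
$$
The first residue is positive and the third is nonnegative. Only the second term can cancel the first pole, which proves (8). The same implication holds with the two conductivities exchanged.

If both conductivities are constant, they are proportional. Otherwise we may assume that $\sigma$ is not constant. Fix $x_1$ with $E\ne0$. Some $x_2$ has $\kappa\ne0$, so $\tilde E\neq0$ by (8). Now (8) and its symmetric version give $\kappa=\tilde\kappa$ whenever either is nonzero, and hence for almost every $x_2$. Thus $\tilde\sigma=c\sigma$ for a constant $c$.

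Finally, $c\mapsto P(c\sigma)$ is strictly increasing, because the potential is never constant. If $\tilde P=P$, then $c=1$. ∎

In particular, reconstructions with bounded total variation converge to the truth as their misfit vanishes, with a fixed number of electrodes.

**Corollary 3.5.** *Let $(\sigma_t)$ and $(\sigma_t^k)$, $k\in\mathbb N$, satisfy Assumptions 2.1 and 2.2 with the same $z$ and $M$, and let $\|\sigma_t^k\|_{BV(\Omega)}\le M$. If $P(\sigma^k_t)\to P(\sigma_t)$ for all $t$, then $\sigma_t^k\to\sigma_t$ in $L^1(\Omega)$ for all $t$.*

*Proof.* The functions $a_t^k$ are bounded in $BV$. By the Arzelà–Ascoli theorem, any subsequence has a further subsequence along which $a^k$ converges in $C([0,T];L^1)$ and $b^k$ in $C([0,T];C^1_{\rm loc})$.

The limit satisfies Assumption 2.1, whose derivative bounds can be expressed through divided differences. The flows converge as well, so $\sigma_t^k$ converges in $L^1$ to the conductivity $\bar\sigma_t$ of the limit evolution. Then $P(\bar\sigma_t)=P(\sigma_t)$ for all $t$, and Theorem 3.4 gives $\bar\sigma_t=\sigma_t$. ∎

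## 4 Online reconstruction

Theorem 3.4 uses derivatives of all orders. For differentiable conductivities, the second and third are enough. We fix $\lambda\in(0,1/2]$ and a compact $K\subset\Omega$, and work with
$$
\Sigma:=\{\sigma\mid\|\sigma\|_{C^{1,\lambda}}\le M,\ \sigma\ge M^{-1},\ \sigma=1\text{ outside }K\}.
$$
For $\sigma\in\Sigma$, we write $\beta:=\nabla\log\sigma$ and $E:=\sqrt\sigma\,\nabla u$.

### 4.1 A pointwise formula

A *probe* $\boldsymbol\xi$ is a pair or a triple of fields $\xi_j=\omega_j\nabla\psi_j$, where the $\omega_j$ are antisymmetric and the $\psi_j\in C_c^\infty(\mathbb R^d)$ have disjoint supports. We write $\boldsymbol\xi^{x,r}$ for the probe with components $\xi_j((\cdot-x)/r)$.

For constant vectors $\beta,E\in\mathbb R^d$, put $f_j:=\beta\cdot\xi_j$ and define the real polynomials
$$
q_{\xi_1\xi_2}(\beta,E):=-2\int f_1E\cdot\Pi(f_2E),\qquad
q_{\xi_1\xi_2\xi_3}(\beta,E):=-\sum_{(i,j,k)}\int f_j\,\Pi(f_iE)\cdot\Pi(f_kE).
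$$
The sum runs over the permutations of $(1,2,3)$.

**Lemma 4.1.** *For every probe $\boldsymbol\xi$, there are $C,r_0>0$ such that*
$$
|r^{-d}P_{\boldsymbol\xi^{x,r}}(\sigma)-q_{\boldsymbol\xi}(\beta(x),E(x))|\le Cr^\lambda\quad\text{for all }\sigma\in\Sigma,\ x\in K,\ r\le r_0 .
$$

*Proof.* For $V\in L^2(\Omega;\mathbb R^d)$, let $RV:=\nabla w$, where
$$
\mathcal B(w,\varphi):=\int_\Omega\sigma\nabla w\cdot\nabla\varphi+\sum_i\frac1{\zeta_i}\int_{\partial\Omega_i}w\varphi=\int_\Omega V\cdot\nabla\varphi\quad\text{for all }\varphi\in H^1(\Omega).
$$
The operator $R$ is bounded and self-adjoint. Solving (6) for small $\rho$ gives
$$
P(\sigma+\rho)-P(\sigma)=\langle\rho\nabla u,(\mathrm{Id}+R\rho)^{-1}\nabla u\rangle.
$$
Since the supports are disjoint, the flows in (7) perturb $\sigma$ additively, with derivatives $\rho_j:=-\xi_j^{x,r}\cdot\nabla\sigma$. The Neumann series thus shows that $P_{\boldsymbol\xi^{x,r}}(\sigma)$ equals
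$$
-2\langle\rho_1\nabla u,R(\rho_2\nabla u)\rangle\quad\text{or}\quad\sum_{(i,j,k)}\langle R(\rho_i\nabla u),\rho_jR(\rho_k\nabla u)\rangle \tag{9}
$$
for a pair or a triple, respectively.

We claim that for $V$ supported in $B(x,cr)$, with $c$ fixed and $r$ small,
$$
\|RV-\sigma(x)^{-1}\Pi V\|_{L^2(\Omega)}\le Cr^{1/2}\|V\|_{L^2}. \tag{10}
$$
Let $w_0:=\sigma(x)^{-1}\sum_i\partial_i\Gamma*V_i$, so that $\nabla w_0=\sigma(x)^{-1}\Pi V$. Then
$$
\mathcal B(w-w_0,\varphi)=\int_\Omega(\sigma(x)-\sigma)\nabla w_0\cdot\nabla\varphi-\sigma(x)\int_{\partial\Omega}\partial_\nu w_0\,\varphi-\sum_i\frac1{\zeta_i}\int_{\partial\Omega_i}w_0\varphi .
$$
On $\partial\Omega$, both $w_0$ and $\nabla w_0$ are $O(r^{d/2}\|V\|_{L^2})$. Moreover, $\|\nabla w_0\|_{L^2}\le C\|V\|_{L^2}$, and
$$
|\nabla w_0(x')|\le Cr^{d/2}|x'-x|^{-d}\|V\|_{L^2}\quad\text{for }|x'-x|\ge2cr.
$$
As $\sigma$ is Lipschitz, it follows that $\|(\sigma(x)-\sigma)\nabla w_0\|_{L^2(\Omega)}\le Cr|\log r|^{1/2}\|V\|_{L^2}$. Coercivity of $\mathcal B$ now gives (10).

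By interior Schauder estimates, $\nabla u$ is uniformly $C^\lambda$ near $K$. On the support of $\rho_j$, we therefore have
$$
\rho_j=-\sigma(x)f_j((\cdot-x)/r)+O(r^\lambda),\qquad\nabla u=\sigma(x)^{-1/2}E(x)+O(r^\lambda).
$$
We insert these and (10) into (9), and rescale. The powers of $\sigma(x)$ cancel, and the claim follows. ∎

The cubic response contains one more factor of $\beta$ than the quadratic one. The next lemma lets us isolate that factor. For $i\ne j$, define
$$
A_{ij}(\beta,E):=(\beta_i+\mathrm i\beta_j)^2(E_i+\mathrm iE_j)^2,\qquad
B_{ij}(\beta,E):=\beta_i(\beta_i^2+\beta_j^2)(E_i^2+E_j^2).
$$
Then
$$
\sum_{j\ne i}B_{ij}=\beta_iD_i,\qquad\text{where}\quad D_i:=\sum_{j\ne i}|A_{ij}|\ge\beta_i^2|E|^2. \tag{11}
$$

**Lemma 4.2.** *Each $A_{ij}$ is a finite complex linear combination of polynomials $q_{\xi_1\xi_2}$. Each $B_{ij}$ is a finite real linear combination of polynomials $q_{\xi_1\xi_2\xi_3}$.*

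*Proof.* Let $\mathcal S_2$ and $\mathcal S_3$ be the complex spans of the two families. They are finite-dimensional, and hence closed under pointwise limits.

Take $\xi_m=J_{ij}\nabla\psi_m$. Then $f_m=\partial_c\psi_m$, where $c:=J_{ij}^T\beta$ and $\partial_c:=c\cdot\nabla$. Let the $\psi_m$ be mollifiers that concentrate at distinct points $x_m$. Away from $x_m$, the field $\Pi(f_mE)$ converges smoothly to $H(\cdot-x_m)$, where $H:=\nabla\partial_c\partial_E\Gamma$. It follows that
$$
\partial_c^2\partial_E^2\Gamma(x)\in\mathcal S_2\quad\text{for all }x\ne0. \tag{12}
$$
Likewise, $\mathcal S_3$ contains the sum, over the permutations $(m,m',m'')$ of $(1,2,3)$, of
$$
\partial_c\bigl[H(\cdot-x_{m'})\cdot H(\cdot-x_{m''})\bigr](x_m).
$$

Put $x_1=sx$, $x_2=0$ and $x_3=-x'$, multiply by $s^{d+2}$, and let $s\searrow0$. The field $H$ is homogeneous of degree $-d-1$, while $\partial_cH$ is even and homogeneous of degree $-d-2$. The limit is therefore $4\,\partial_cH(x)\cdot H(x')$, and
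$$
\sum_{m=1}^d\partial_m\partial_c^2\partial_E\Gamma(x)\;\partial_m\partial_c\partial_E\Gamma(x')\in\mathcal S_3\quad\text{for all }x,x'\ne0. \tag{13}
$$

Let $k:=e_i+\mathrm ie_j$, so that $k\cdot k=0$. Suppose that a homogeneous polynomial $\pi$ satisfies $\pi(\partial)\Gamma=0$ off the origin. Then $\pi(\partial)\Gamma=\pi_1(\partial)\delta_0$ for a polynomial $\pi_1$. Applying $\Delta$ shows that $\pi(\zeta)=(\zeta\cdot\zeta)\pi_1(\zeta)$, so $\pi(k)=\pi(\bar k)=0$. By linear algebra, on homogeneous polynomials of a fixed degree, evaluation at $k$ or $\bar k$ is thus a finite linear combination of the functionals $\pi\mapsto\pi(\partial)\Gamma(x)$, $x\ne0$.

Applying this to (12), and to each of the two variables in (13), we obtain
$$
(c\cdot k)^2(E\cdot k)^2\in\mathcal S_2,\qquad(k\cdot\bar k)(c\cdot k)^2(c\cdot\bar k)|E\cdot k|^2\in\mathcal S_3 .
$$
Since $c\cdot k=-\mathrm i\,\beta\cdot k$, the first polynomial is $-A_{ij}$. The second is a nonzero multiple of $(\beta\cdot k)|\beta\cdot k|^2|E\cdot k|^2$, whose real part is $B_{ij}$. ∎

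We fix such representations once and for all. They involve finitely many probes and depend only on $d$.

To divide in (11), we need to know that $E$ is rarely small.

**Lemma 4.3.** *There are $\gamma\in(0,1]$ and $C$ such that $\int_K|E|^{-\gamma}\le C$ for all $\sigma\in\Sigma$.*

*Proof.* We use the Muckenhoupt property of $|\nabla u|$, due to Garofalo and Lin [14]. See [3] for the dependence of the constants, and for $d=2$ add a dummy variable. It gives the following. If $\sigma\in\Sigma$, $\operatorname{div}(\sigma\nabla u)=0$ in $B(x,4s)$, and
$$
0<\|\nabla u\|_{L^2(B(x,4s))}\le C_0\|\nabla u\|_{L^2(B(x,s))},
$$
then
$$
\int_{B(x,s)}|\nabla u|^{-\gamma}\le C\|\nabla u\|_{L^2(B(x,s))}^{-\gamma},
$$
where $\gamma\in(0,1]$ and $C$ depend only on $d,M,s,C_0$.

Cover $K$ by finitely many balls $B(x,s)$ with $B(x,4s)\Subset\Omega$. By unique continuation, $\nabla u$ vanishes identically on none of them. The set $\Sigma$ is compact in $L^\infty$, and $\sigma\mapsto u\in H^1(\Omega)$ is continuous. All the norms above are therefore bounded above and away from zero, uniformly on $\Sigma$. The claim follows. ∎

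### 4.2 The method and its error

---

**Algorithm 1** Online correlation imaging.

**Require:** The dither $z$, the operator $\Lambda$ of order $\mu$, the set $K$, and $\lambda$. A level $\varepsilon\in(0,1)$, and samples $y(t)$ for $t\in\tau\mathbb N$, with a dyadic frame interval $\tau\le\varepsilon$.

1. Set $\varepsilon_l:=\varepsilon^{10^{-l}}$. For $l=1,2,3$, let $h_l$ be the least dyadic number with $h_l\ge\varepsilon_{l-1}^{3/5}$.
2. Set $r:=\varepsilon_3^{1/(3\mu+d+5)}$, $\delta:=r^{\lambda/2}$, and $t_*:=12\sqrt{h_3}$.

**For** $t\in h_3\mathbb N$ with $t\ge t_*$:

3. *(Correlation step)* For $x\in K$ and each fixed probe, with $\boldsymbol\eta:=\boldsymbol\xi^{x,r}$, compute
$$
\hat q_{\xi_1\xi_2}(x):=r^{-d}\mathcal D^{h_2}_{\eta_1}\mathcal D^{h_1}_{\eta_2}y(t)\quad\text{or}\quad
\hat q_{\xi_1\xi_2\xi_3}(x):=r^{-d}\mathcal D^{h_3}_{\eta_1}\mathcal D^{h_2}_{\eta_2}\mathcal D^{h_1}_{\eta_3}y(t).
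$$
4. *(Division step)* Form $\hat A_{ij}$ and $\hat B_{ij}$ from the $\hat q$ by the linear combinations of Lemma 4.2, and set
$$
\hat D_i:=\sum_{j\ne i}|\hat A_{ij}|,\qquad \hat\beta_i:=\frac{\sum_{j\ne i}\hat B_{ij}}{\hat D_i+\delta}.
$$
5. *(Integration step)* Output $\hat\sigma_t:=\exp\bigl(\sum_i\partial_i\Gamma*(1_K\hat\beta_i)\bigr)$.

---

The method does not use the drift, the source, the electrode positions, or the contact impedances.

**Theorem 4.4 (Online reconstruction at a Hölder rate).** *Let Assumptions 2.1 and 2.3 hold, and let $\sigma_t\in\Sigma$ for all $t$. There are $C,\alpha,\varepsilon_*>0$ with the following property. If $\varepsilon\le\varepsilon_*$ and $|y(t)-P(\sigma_t)|\le\varepsilon$ on every frame, then Algorithm 1 satisfies*
$$
\|\hat\sigma_t-\sigma_t\|_{L^\infty(\Omega)}\le C\varepsilon^\alpha\quad\text{for all }t\in h_3\mathbb N\cap[t_*,T].
$$
*The constants depend only on $\Omega$, the electrode configuration, and $K,M,\lambda,\Lambda,C_z$.*

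*Proof.* The output at time $t$ uses only data from $[t-t_*,t]$, and $t_*\le12$. Restarting the flow at $t-t_*$ preserves Assumption 2.1 and the quantities (7). We may therefore use Lemma 2.9 with constants that do not depend on $T$.

For small $r$, the components $\eta_j$ of the rescaled probes lie in $\mathcal V$. They satisfy $\|\Lambda\eta_j\|_{L^2}\le Cr^{-\mu}$ and $\|\eta_j\|_{C^k}\le C_kr^{-k}$. We have
$$
L_{\eta_2}L_{\eta_3}F=D_\phi^2F[\eta_2\circ\phi,\eta_3\circ\phi]+D_\phi F[(D\eta_3\,\eta_2)\circ\phi].
$$
Differentiating twice more shows that $C_G\le Cr^{-4}$ for this observable. The same bound holds for $F$ and $L_{\eta_j}F$.

By the choice of steps, $\varepsilon_{l-1}h_l^{-3/2}+h_l^{1/6}\le3\varepsilon_l$, and $h_3\mathbb N\subset h_2\mathbb N\subset h_1\mathbb N\subset\tau\mathbb N$. Repeated use of Lemma 2.9 thus bounds the error after $l$ filters by $Cr^{-l\mu-4}\varepsilon_l$. With Lemma 4.1 and the choice of $r$, this gives
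$$
|\hat q_{\boldsymbol\xi}(x)-q_{\boldsymbol\xi}(\beta(x),E(x))|\le Cr^{-3\mu-d-4}\varepsilon_3+Cr^\lambda\le C\delta^2 .
$$

By (11), we then have $|\hat D_i-D_i|\le C\delta^2$ and $|\sum_{j\ne i}\hat B_{ij}-\beta_i\hat D_i|\le C\delta^2$. For small $\varepsilon$, also $\hat D_i+\delta\ge(D_i+\delta)/2$. Hence, on $K$,
$$
|\hat\beta_i-\beta_i|\le\frac{C\delta^2+|\beta_i|\delta}{\hat D_i+\delta}
\le C\delta+\frac{2|\beta_i|\delta}{\beta_i^2|E|^2+\delta}
\le C\delta+C\min\Bigl\{1,\frac{\sqrt\delta}{|E|}\Bigr\}.
$$
Since $\min\{1,s\}^{d+1}\le s^\gamma$, Lemma 4.3 yields
$$
\|\hat\beta-\beta\|_{L^{d+1}(K)}\le C\delta^{\gamma/(2d+2)}.
$$

Finally, $\log\sigma_t$ is supported in $K$, so $\log\sigma_t=\sum_i\partial_i\Gamma*\beta_i$. As $\nabla\Gamma\in L^{(d+1)/d}_{\rm loc}$, Hölder's inequality gives the same bound for $\|\log\hat\sigma_t-\log\sigma_t\|_{L^\infty(\Omega)}$. The claim follows because $\delta$ is a positive power of $\varepsilon$. ∎

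**Corollary 4.5 (Hölder stability).** *Let two evolutions with the same dither satisfy the hypotheses of Theorem 4.4. Then, for some $\alpha>0$ and a constant $C$ that may also depend on $T$,*
$$
\sup_{0\le t\le T}\|\sigma_t-\tilde\sigma_t\|_{L^\infty(\Omega)}\le C\sup_{0\le t\le T}|P(\sigma_t)-P(\tilde\sigma_t)|^\alpha .
$$

*Proof.* Let $\varepsilon>0$ bound the difference of the signals. The conductivities are bounded, so we may assume that $\varepsilon$ is small. The data $y(t)=P(\sigma_t)$ are admissible for both evolutions, and Theorem 4.4 gives the bound at the output times.

Every other time lies within $t_*+h_3$ of an output time, and this distance is bounded by a constant times a positive power of $\varepsilon$. Both evolutions are Lipschitz from $[0,T]$ to $L^\infty(\Omega)$, because $\nabla\sigma_t$, $v_t$ and $\dot a_t$ are bounded. Decreasing $\alpha$ if necessary proves the claim. ∎

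## 5 Conclusions

Under weak known stirring, dynamic EIT is better posed than static EIT. One current determines every bounded measurable conductivity, even when the main flow is unknown. On the class $\Sigma$, an explicit causal method recovers the conductivity at a Hölder rate, which is impossible from static boundary data of any extent [25].

The results have limits. The dither must be known and rough in time, and the whole medium must follow it, so rigid bodies that resist it are not covered. The rate requires stirring at all scales. For discontinuous conductivities, or finitely many stirrers, we prove uniqueness and convergence but no rate. Our exponent $\alpha$ is very small, and we make no claim about the numerical performance of Algorithm 1.

## Appendix A The dithers and their properties

In this appendix we verify Examples 2.4 and 2.5. Fix $s_0>d/2+2$, and in Example 2.5 also $s_0<s-d/2$. For fields supported in $\overline\Omega$, the embedding $H^s\hookrightarrow H^{s_0}$ is Hilbert–Schmidt. In both examples, $z$ is therefore a Brownian motion in $H^{s_0}\hookrightarrow C^2$ with values vanishing on $\partial\Omega$. Its paths have the regularity required by Assumption 2.1.

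**Lemma A.1.** *In both examples, $z$ almost surely excites every $\xi\in\mathcal X$ in the $H^{s_0}$-closed span of the $\eta_k$. In Example 2.5, Assumptions 2.2 and 2.3 hold almost surely.*

*Proof.* The closed span is the support of the law of $z_1$. Divide an interval with rational endpoints into $m$ equal parts of length $h$. The normalised increments $h^{-1/2}(z_{t+h}-z_t)$ are independent copies of $z_1$. Each lies within $\varepsilon$ of $\xi$ in $C^1$ with a fixed positive probability, so the probability that none does tends to zero as $m\to\infty$.

As $h^{-1/2}h\to0$, this gives (3) almost surely. It suffices to consider countably many intervals, values of $\varepsilon$, and fields $\xi$, which proves the first claim. In Example 2.5, the closed span contains $\mathcal V$, so Assumption 2.2 holds.

For Assumption 2.3, note that
$$
Z_j=h^{-3/2}\int_{-h}^h(h-|s'|)\,dz_{t_j+s'}.
$$
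Thus $Z_1,\dots,Z_n$ are independent copies of $\sqrt{2/3}\,z_1$. By the choice of $\Lambda$,
$$
\mathbb E\,\langle Z_j,\Lambda\xi\rangle_{L^2}Z_j=\sum_k\langle\eta_k,\xi\rangle_{H^s}\eta_k=\xi\quad\text{for all }\xi\in\mathcal V .
$$

Put $Y_j:=(Z_j\otimes Z_j,\|Z_j\|^2_{H^{s_0}})$. These variables take values in the Hilbert space $(H^{s_0}\otimes H^{s_0})\times\mathbb R$ and have all moments. The Marcinkiewicz–Zygmund inequality gives
$$
\mathbb E\Bigl\|\frac1n\sum_{j=1}^n(Y_j-\mathbb EY_j)\Bigr\|^{24}\le Cn^{-12}.
$$
Hence this norm exceeds $n^{-1/3}\le h^{1/6}$ with probability at most $Cn^{-4}\le Ch^2$.

There are at most $T/h$ windows for each dyadic $h$. By the Borel–Cantelli lemma, almost surely only finitely many windows are exceptional. Absorbing them into $C_z$ gives both bounds, simultaneously for all $\xi$. ∎

Together with Lemma A.1, the next lemma proves Example 2.4.

**Lemma A.2.** *Let $\Omega$ be the unit ball. Any $C^1$-closed Lie subalgebra $\mathfrak g\subset\mathcal X$ that contains the fields of Example 2.4 contains $\mathcal V$.*

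*Proof.* We write radial functions in the variable $\varrho=|x|^2$, and use primes for $\varrho$-derivatives. Let $\mathcal C$ be the smooth functions of $\varrho\in[0,1]$ that vanish near $1$, extended by zero. The function $\psi_0=e^{-3/(1-\varrho)}$ satisfies $\psi_0'<0<\psi_0''$ on $[0,1)$. Hence every $c\in\mathcal C$ is a smooth function of $\psi_0'^{\,2}$ that vanishes near zero. The same holds for $c/\psi_0$, $c/\psi_0'$ and $c/(\psi_0\psi_0')$.

*Step 1: translations.* For $J=J_{ij}$, we have $[J\nabla\psi,J\nabla\chi]=J\nabla(J\nabla\psi\cdot\nabla\chi)$. The operator $J\nabla\psi_0\cdot\nabla$ is $2\psi_0'$ times the angular derivative in the $(i,j)$-plane. Repeated brackets with $J\nabla\psi_0$ therefore give
$$
J\nabla(\psi_0\psi_0'^{\,2m}x_i)\in\mathfrak g\quad\text{and}\quad J\nabla(\psi_0\psi_0'^{\,2m+1}x_j)\in\mathfrak g\qquad(m\ge0).
$$
By polynomial approximation in $C^2$, the fields $J\nabla(cx_i)$ and $J\nabla(cx_j)$ lie in $\mathfrak g$ for all $c\in\mathcal C$. Where $c\equiv1$, they equal $e_j$ and $-e_i$. Taking brackets with them shows that the elements of $\mathfrak g$ with compact support in $\Omega$ are closed under partial differentiation.

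*Step 2: radial profiles.* We claim that $J_{ij}\nabla c\in\mathfrak g$ for all $c\in\mathcal C$.

Let first $d\ge3$. For radial $f_1,f_2$ and antisymmetric $\omega_1,\omega_2$,
$$
[f_1\omega_1x,f_2\omega_2x]=f_1f_2(\omega_2\omega_1-\omega_1\omega_2)x.
$$
The antisymmetric matrices are spanned by their commutators, so $\psi_0'^{\,m}\omega x\in\mathfrak g$ for all $\omega$ and $m\ge1$. Polynomial approximation gives $J_{ij}\nabla c=2c'J_{ij}x\in\mathfrak g$.

For $d=2$, Step 1 shows that $\mathfrak g$ contains $J\nabla\operatorname{div}(cx)=2J\nabla(\varrho c)'$. This covers every profile in $\mathcal C$ with zero integral over $[0,1]$. Choose $c_m\in\mathcal C$ converging to $\psi_0$ in $C^2$. For any $c\in\mathcal C$, the profiles $c-c_m\int c/\!\int c_m$ have zero integral and converge to $c-\psi_0\int c/\!\int\psi_0$. Since $J\nabla\psi_0\in\mathfrak g$, the claim follows.

*Step 3: density.* If $H$ is a homogeneous harmonic polynomial of degree $m$, then $H(\partial)c=2^mH(x)c^{(m)}$ by Hobson's formula. The map $c\mapsto c^{(m)}$ sends $\mathcal C$ onto itself. Steps 1 and 2 thus give $J_{ij}\nabla(Hc)\in\mathfrak g$ for all $c\in\mathcal C$.

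Every polynomial is a sum of terms $\varrho^kH$, so $J_{ij}\nabla(\pi c)\in\mathfrak g$ for every polynomial $\pi$. Given $\psi\in C_c^\infty(\Omega)$, take $c=1$ on its support and approximate $\psi$ by polynomials in $C^2(\overline\Omega)$. This shows that $J_{ij}\nabla\psi\in\mathfrak g$. ∎
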